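\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{Th}{Theorem}[section]
\newtheorem{propo}[Th]{Proposition}
\newtheorem{lem}[Th]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[Th]{Definition}
\newtheorem{rmq}[Th]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\Ex}{\mathcal E}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\pr}{pr}

\title[Regularization in finite dimension]{Regularization by free additive noise in finite dimension: densities and level repulsion at all scales}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{60B20, 46L54}
\keywords{Free convolution, regularization, polynomials in random matrices, Wegner estimate, level repulsion, local limit theorem}

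\begin{document}

\begin{abstract}
Free convolution smooths the limiting spectrum of a sum of large random matrices. We prove that the smoothing is already present in finite dimension, at all scales, and for polynomials as well as sums. Evaluate a self-adjoint non-composite polynomial in several variables at arbitrary bounded $N\times N$ matrices, each perturbed by an independent Gaussian or Haar-rotated noise with atomless limit law. Outside a finite set of energies which depends only on the polynomial, the $k$-point correlation function of the eigenvalues is at most $CN^k\prod_{a<b}\min(1,N|x_a-x_b|)^\beta$ and is $CN^{k+1}$-Lipschitz. This contains the optimal Wegner, Minami and level repulsion estimates. Together with the universality theorem of Guionnet, Huang and Wang, it implies that the mean spectral measure of every self-adjoint polynomial in GUE matrices converges in total variation. For $A+UBU^*$ and for rectangular sums $A+UBV$, we bound the mean density for arbitrary nondegenerate limit laws, outside an explicit finite set. In the rectangular case we also establish the hole at the origin in finite dimension, without infinite divisibility.
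\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

How regular is the spectrum of a matrix once a second matrix, in generic position, has been added to it? In the limit of large dimension, this is a question of free probability. If the spectral measures of Hermitian matrices $A_N,B_N$ tend to $\mu,\nu$ and $U$ is a Haar unitary matrix, then that of $A_N+UB_NU^*$ tends to $\mu\boxplus\nu$, by Voiculescu's theorem \cite{Vo}. The singular values of a rectangular sum $A_N+UB_NV$ are described in the same way by the convolution $\boxplus_\lambda$ of Benaych-Georges \cite{BG}.

These operations smooth measures \cite{Bi,BV,Be1,Be2}. Belinschi, Benaych-Georges and Guionnet \cite{BBG} found a class of arbitrarily small perturbations whose free convolution with any law has a positive analytic density. In the rectangular case they discovered that an infinitely divisible perturbation usually opens a hole around the origin. They point out that this repulsion is proved only in the limit, in contrast with estimates for finite matrices such as \'Sniady's \cite{Sn}.

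The same reservation applies to the other results just quoted, since purely atomic measures can converge weakly to an analytic density. We therefore ask whether the matrices themselves are regularized. Let $\rho_k$ be the $k$-point correlation function of the eigenvalues of an $N\times N$ random matrix, real symmetric ($\beta=1$) or complex Hermitian ($\beta=2$). For $I\subset\R$, consider the following property.

\medskip
\noindent{\rm (R)} {\it For every $k$ there is $C$ such that, for all $N\ge C$, the function $\rho_k$ exists on $I^k$, is $CN^{k+1}$-Lipschitz there, and satisfies}
\begin{equation}\label{R}
\rho_k(x_1,\dots,x_k)\le C\,N^k\prod_{a<b}\min\big(1,N|x_a-x_b|\big)^\beta .
\end{equation}

The bound \eqref{R} contains the estimates of Wegner \cite{We} and Minami \cite{Mi}. By integration it gives, for all $\eps>0$, every interval $J\subset I$ of length $\eps/N$, and bounded $I$,
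\begin{gather*}
\PP(J\text{ contains at least $k$ eigenvalues})\le C\eps^{k+\beta k(k-1)/2},\\
\PP\big(\text{two eigenvalues in $I$ are closer than }\eps N^{-1-1/(\beta+1)}\big)\le C\eps^{\beta+1}.
\end{gather*}
These are the exponents of the GOE and GUE, so they cannot be improved.

Estimates of this strength are known for a few models. Erd\H os, Schlein and Yau \cite{ESY} proved the Wegner estimate and optimal level repulsion for Hermitian Wigner matrices with smooth entries. Aizenman, Peled, Schenker, Shamis and Sodin \cite{APSSS} proved Wegner and Minami estimates for a Gaussian perturbation of an arbitrary matrix. Both works use the independence of one row from the rest of the matrix, which is lost in $A+UBU^*$ and in nonlinear polynomials. For these two models one has local laws down to the scale $N^{-1+\eps}$ \cite{BES,EKN}, and weak convergence of the local statistics to the sine process. The latter is due to Che and Landon \cite{CL} for sums, and to Guionnet, Huang and Wang \cite{GHW} for polynomials in Wigner matrices. Such results do not bound a density. To our knowledge, even the case $k=1$ of \eqref{R} was open for both models, apart from special cases.

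Our main result, Theorem \ref{main}, states that (R) holds for
$$P(A_1+Y_1,\dots,A_n+Y_n),$$
where $P$ is any self-adjoint non-composite polynomial in at least two variables, the $A_j$ are arbitrary bounded deterministic matrices, and the $Y_j$ are independent noises. The noises may be Gaussian of any fixed variance, or Haar conjugates of bounded matrices with any atomless limit law. The set $I$ is any compact set avoiding the finitely many $x$ for which $P-x$ factors. No convergence of the $A_j$ is required, and there is no bulk or stability assumption. In section \ref{conv} we combine this with \cite{GHW} to get locally uniform convergence of correlation functions, and Voiculescu's theorem for GUE matrices in total variation. In section \ref{sums} we treat $A+UBU^*$ for limit laws which may have atoms and heavy tails. The exceptional set is then $\{a+b:\mu(\{a\})+\nu(\{b\})\ge1\}$, and it cannot be reduced.

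In the rectangular case, Theorem \ref{rect} bounds the mean density of singular values. Proposition \ref{hole} shows that the hole of \cite{BBG} is present in finite dimension with overwhelming probability, for all laws such that $\mu(\{0\})+\nu(\{0\})<1$.

The proofs use no local law. We move the Haar matrix along a few rotations of bounded rank. On such a slice, the condition that $x$ be an eigenvalue is algebraic of bounded degree, and counting solutions bounds the density. This is a Crofton-type argument, in the spirit of Kane's bound on the Gaussian surface area of algebraic hypersurfaces \cite{Ka}. Counting level sets of eigenvector coordinates as well produces the repulsion factor, and counting level sets of a derivative produces the Lipschitz bound. One must then show that the eigenvalues really move under rotations. This comes from a rectangular phenomenon: an eigenvector which does not respond solves an overdetermined system. Non-compositeness enters through Vol\v ci\v c's free Bertini theorem \cite{Vol}, as it does in \cite{GHW}.

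We prove nothing at the exceptional energies, and we obtain lower bounds on densities only in the setting of section \ref{conv}.

\section{Prerequisites in geometry and random matrix background}

\subsection{Notation}
Put $\F=\R$ if $\beta=1$ and $\F=\C$ if $\beta=2$, and let $U_\beta(N)$ be the corresponding orthogonal or unitary group. Dimensions are taken over $\F$. We write $\|\cdot\|$ for the operator norm and $|\cdot|$ for the Euclidean or Hilbert--Schmidt norm. An \emph{$\ell$-frame} is an $N\times\ell$ matrix with orthonormal columns. The letters $C,c$ denote positive constants independent of $N$ and $\delta$.

The correlation functions are defined by
$$\E\sum_{i_1,\dots,i_k\text{ distinct}}f(\lambda_{i_1},\dots,\lambda_{i_k})=\int f\rho_k\,dx .$$
A bound on $\rho_k$ includes the assertion that this density exists.

An event depending on $N$ and $\delta\in(0,1)$ is \emph{negligible} if its probability is at most $(C\delta^c)^N$ for all $\delta$ and all $N\ge C$. It suffices to check this for small $\delta$. The property is preserved by replacing $\delta$ with $C\delta^c$, and by taking a union of $(N/\delta)^C$ events with uniform constants. A negligible event has probability at most $C_p\delta^p$ for $N\ge N_p$, for every $p$.

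\subsection{Semi-algebraic sets and polynomials}
We use two facts from real algebraic geometry \cite[Theorems 9.3.2 and 2.6.6, Proposition 2.6.2]{BCR}.

\begin{Th}\label{semi}
{\rm(i)} In a semi-algebraic family of sets, the number of connected components is bounded.

{\rm(ii)} Let $e,h$ be continuous semi-algebraic functions on a closed semi-algebraic set, with $e=0$ wherever $h=0$. Then $|e(y)|^m\le C(1+|y|)^m|h(y)|$ for some $C,m$.
\end{Th}

We also use that, on polynomials of bounded degree in Gaussian variables, the $L^p$ quasi-norms, $0<p<\infty$, are equivalent, with constants independent of the number of variables \cite[Theorem 5.10]{Ja}.

Let $\C\langle z\rangle$ be the free algebra on self-adjoint letters $z_1,\dots,z_n$. A polynomial is \emph{composite} if it equals $f(Q)$ with $Q\in\C\langle z\rangle$ and $f$ a one-variable polynomial of degree at least $2$. Set
$$\Ex(P)=\{x\in\R:\ P-x\text{ is a product of two nonconstant elements of }\C\langle z\rangle\}.$$

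\begin{Th}[{\cite[Theorem 3.2 and Lemma 2.4]{Vol}}]\label{bertini}
Let $P\in\C\langle z\rangle$ be nonconstant.

{\rm(i)} If $P$ is not composite, then $\Ex(P)$ is finite.

{\rm(ii)} For $N$ large, $X\mapsto\det P(X)$ is nonconstant on $M_N(\C)^n$.
\end{Th}

\subsection{Random frames and diffuse matrices}
We shall repeatedly use the following covering bound. If a set consists of points of norm at most $R$ lying within $\delta\le R$ of a subspace $S$, then it contains a $4\delta$-net of at most $(3R/\delta)^{\beta\dim S}$ points.

In the next lemma we are in one of two situations. In the first, $E=\F^{N\times\ell}$, $\mathcal V$ is the set of $\ell$-frames and $G=U_\beta(N)$. In the second, $E=\C^{N_1}\oplus\C^{N_2}$ with $N_1+N_2=N$, $\mathcal V$ is the product of the two unit spheres, $G=U(N_1)\times U(N_2)$ and $\ell=2$.

\begin{lem}\label{frames}
Let $g$ be Haar distributed on $G$, let $S,T$ be subspaces of $E$, and let $0<\delta\le1$. With $C$ depending only on $\ell$:

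{\rm(i)} for $F\in\mathcal V$, $\ \PP(\dist(gF,T)\le\delta)\le C^N\delta^{\beta(\codim T-\ell^2)}$;

{\rm(ii)} the probability that some $F\in\mathcal V$ lies within $\delta$ of both $S$ and $gT$ is at most $C^N\delta^{\beta(\codim T-\dim S-\ell^2)}$.
\end{lem}

\begin{proof}
On a unit sphere of real dimension $m$, a ball of radius $\delta$ has normalized measure at most $(C\delta)^m$. Conditioning on one column at a time, we see that $gF$ falls in a given ball of radius $4\delta$ with probability at most $C^N\delta^{\beta(\dim E-\ell^2)}$. A net of the points of $\mathcal V$ near $T$ gives (i). Applying (i) to each point of a net of the points of $\mathcal V$ near $S$ gives (ii).
\end{proof}

\begin{defi}\label{diffuse}
A sequence $Y=Y_N$ of random self-adjoint matrices is \emph{diffuse} if $\sup_N\E\|Y\|^p<\infty$ for all $p$, and if for all $r\ge1$ and $\eta\in(0,1)$ there is $C$ such that
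$$\PP(|YW-T|\le\delta)\le C^N\delta^{\beta(r-\eta)N}$$
for all $N\ge C$, all $r$-frames $W$, all $T\in\F^{N\times r}$ and all $\delta>0$.
\end{defi}

\begin{lem}\label{examples}
The following are diffuse.

{\rm(i)} Wigner matrices for which the real components of the entries $\sqrt N\,Y_{ij}$, $i\le j$, are independent, centered, uniformly subgaussian, and have uniformly bounded densities. This includes every nonzero multiple of the GOE or GUE.

{\rm(ii)} Matrices $UBU^*$, where $U$ is Haar distributed on $U_\beta(N)$, and $B$ is deterministic, bounded in norm, with a spectral measure tending to an atomless law.
\end{lem}

\begin{proof}
We may assume that $\delta$ is small.

(i) The norm bound is standard. The map $Y\mapsto\sqrt2(1-WW^*)YW$ is, up to an isometry, an orthogonal projection of real rank $m=\beta r(N-r)$. If a vector has independent coordinates with densities at most $K$, its projections of rank $m$ have density at most $(CK)^m$ \cite[Theorem 1.1]{RV}. Here $K\le C\sqrt N$. Multiplying by the volume of a ball bounds the probability by $(C\delta)^m$.

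(ii) Take $B=\operatorname{diag}(b_i)$. Choose $\kappa>0$ such that, for large $N$, each closed interval of length $2\kappa$ contains at most $\eta N/2r$ of the $b_i$. Write $T=WW^*T+W'b$, where $(W,W')$ is a $2r$-frame, and let $a$ be the self-adjoint part of $W^*T$. Multiplying $W$ and $T$ on the right by a unitary, we may assume $a=\operatorname{diag}(a_s)$. On the event in question $|W^*T-a|\le\delta$, so the frame $(F,F')=U^*(W,W')$ satisfies $|BF-Fa-F'b|\le2\delta$. Consider the subspace on which the entry $(i,s)$ of $BF-Fa-F'b$ vanishes whenever $|b_i-a_s|>\kappa$. It has codimension at least $(r-\eta/2)N$. Adjusting these entries of $F$ shows that $(F,F')$ is within $2\delta/\kappa$ of it. Now apply Lemma \ref{frames}(i).
\end{proof}

\section{Regularization by a random rotation}

\subsection{A general criterion}
Let $G$ be $U_\beta(N)$ or, when $\beta=2$, the block-diagonal group $U(N_1)\times U(N_2)$. Fix self-adjoint matrices $A_1,\dots,A_n,B$ and a self-adjoint polynomial $P$ of degree $d\ge1$, all with coefficients in $\F$. For $g\in G$ put
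$$Y=gBg^*,\qquad X=(A_1+Y,A_2,\dots,A_n),\qquad H(g)=P(X).$$
An element $Z$ of the Lie algebra $\mathfrak g$ acts on functions by $Zf(g)=\frac d{d\theta}f(e^{\theta Z}g)|_{\theta=0}$. We equip $\mathfrak g$ with the Hilbert--Schmidt scalar product. We write $\pr$ for the identity map when $G=U_\beta(N)$, and for the block-diagonal part otherwise.

Let $\partial P=\sum c\,u\otimes v$, where the sum runs over all ways of writing a term of $P$ as $c\,uz_1v$ with words $u,v$. For a $k$-frame $\psi$ and a self-adjoint $k\times k$ matrix $\gamma$, put
$$D(\gamma)=\sum c\,v(X)\,\psi\gamma\psi^*\,u(X).$$
This matrix is self-adjoint. Since $ZY=[Z,Y]$, we have
\begin{equation}\label{grad}
\Tr\big(\gamma\,\psi^*(ZH)\psi\big)=\Tr\big(Z\,[Y,D(\gamma)]\big).
\end{equation}
Thus the response of the compression $\psi^*H\psi$ to rotations is measured by
$$\sigma(g,\psi)=\min_{|\gamma|=1}\big|\pr[Y,D(\gamma)]\big| .$$

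From now on $g$ is Haar distributed. A \emph{$k$-control} on a Borel set $I\subset\R$ is a function $\tau:G\to[0,1]$ which is almost surely positive, is $1$-Lipschitz for the operator norm, and satisfies $\sigma(g,\psi)\ge\tau(g)$ for every orthonormal family $\psi$ of at most $k$ eigenvectors of $H(g)$ with eigenvalues in $I$. We write $\sum'$ for the sum over $k$-tuples $\lambda=(\lambda_1,\dots,\lambda_k)$ of distinct simple eigenvalues of $H(g)$.

\begin{Th}\label{crit}
The following holds with constants depending only on $P,k,p$.

{\rm(i)} If $\tau$ is a $k$-control on $I$, then for $p\ge0$ and every Borel function $f\ge0$ vanishing outside $I^k$,
$$\E\Big[\tau^{-p}\sum\nolimits'f(\lambda)\Big]\le C\,\E[\tau^{-p-2k^2}]\;N^k\int f(x)\prod_{a<b}\min(1,N|x_a-x_b|)^\beta\,dx .$$

{\rm(ii)} Let $G=U_\beta(N)$, let $I$ be open, and let $\tau$ be a $(k+1)$-control on $I$ with $\tau\le(1+\|B\|+\sum\|A_j\|)^{-1}$. Then the eigenvalues in $I$ are almost surely simple. On $\{x:\dist(x,\R\setminus I)>1/N\}^k$, the first weak derivatives of $\rho_k$ are bounded by $C\,\E[\tau^{-C}]N^{k+1}$.
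\end{Th}

Multiple eigenvalues will be excluded by the following observation.

\begin{lem}\label{multiple}
For almost every $g$, if $\psi$ is an orthonormal pair in a single eigenspace of $H(g)$, then $\pr[Y,D(\gamma)]=0$ for all $\gamma$ of trace zero.
\end{lem}

\begin{proof}
The number of distinct eigenvalues is the rank of the matrix $(\Tr H^{i+j})_{0\le i,j<N}$, which is analytic in $g$. On each component of $G$ it is therefore maximal outside a closed null set. Near a point where it is maximal no eigenvalue splits, so each eigenvalue $\lambda$ and its spectral projection $\Pi$ are smooth. Differentiating $H\Pi=\lambda\Pi$ gives $\Pi(ZH)\Pi=(Z\lambda)\Pi$. Now use \eqref{grad}.
\end{proof}

\subsection{Counting on slices}
Define a random element $Z\in\mathfrak g$ as follows. For $U(N)$, take $Z=iyy^*$ with $y$ a uniform unit vector. For $O(N)$, take $Z=yy'^*-y'y^*$ with $(y,y')$ a uniform $2$-frame. For the block group, choose one of the two blocks at random and do the same there. The law of $Z$ is invariant under conjugation by $G$, and
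$$\|Z\|=1,\qquad e^{\theta Z}=1+Z\sin\theta+Z^2(1-\cos\theta).$$
For $G=U_\beta(N)$ and $\Gamma\in\mathfrak g$, a direct computation gives
\begin{equation}\label{cov}
\E\langle Z,\Gamma\rangle^2=\kappa_N\big(|\Gamma|^2+|\Tr\Gamma|^2\big),
\end{equation}
where $\kappa_N=1/(N(N+1))$ if $\beta=2$ and $\kappa_N=4/(N(N-1))$ if $\beta=1$.

Replacing $y,y'$ by independent Gaussian vectors multiplies $Z$ by an independent positive scalar. Hence, if $Q$ is a polynomial of bounded degree in independent copies of $Z$, homogeneous in each copy, the Gaussian equivalence of moments gives
\begin{equation}\label{moments}
(\E|Q|^2)^{1/2}\le C(\E|Q|^{1/2})^2\le C\,\E|Q| .
\end{equation}
In particular, for all our groups and all $\Gamma\in\mathfrak g$,
\begin{equation}\label{first}
\E|\langle Z,\Gamma\rangle|\ge c|\Gamma|/N .
\end{equation}

Let $Z_1,Z_2,\dots$ be copies of $Z$, and let $w$ and $v_{ab}$ $(1\le a<b\le k)$ be standard Gaussian vectors in $\F^N$, all independent of each other and of $g$. To a tuple $\lambda$ of simple eigenvalues, with unit eigenvectors $\psi_a$, we attach a point $\Phi=(\lambda,\zeta)\in\R^q$ in one of two ways.
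\begin{itemize}
\item[(A)] Fix a set $\mathcal F$ of pairs $a<b$. Let $\zeta=(\zeta_{ab})_{\mathcal F}$ with $\zeta_{ab}=v_{ab}^*\psi_a/w^*\psi_a$. Here $q=k+\beta|\mathcal F|\le k^2$.
\item[(B)] Fix an index $b$ and let $\zeta=N\,Z_1\lambda_b$. Here $q=k+1$.
\end{itemize}
Locally, $\Phi$ is a smooth function of $g$ wherever it is defined. Put $J=\det(Z_1\Phi,\dots,Z_q\Phi)$.

\begin{lem}\label{count}
If $\tau:G\to[0,1]$ is $1$-Lipschitz and almost surely positive, then for $p\ge0$ and Borel $\varphi\ge0$,
$$\E\Big[\tau^{-p}\sum\nolimits'\varphi(\Phi)|J|\Big]\le C\,\E[\tau^{-p-q}]\int_{\R^q}\varphi .$$
\end{lem}

\begin{proof}
For $\theta$ in the torus $(\R/2\pi\mathbb Z)^q$ put $g_\theta=e^{\theta_1Z_1}\cdots e^{\theta_qZ_q}g$. We first fix all the random variables and count the solutions of $\Phi(g_\theta)=(x,\zeta)$.

Let $V$ be the matrix whose columns are the vectors defining $Z_1,\dots,Z_q$. Let $F$ be the matrix with blocks $u(X)V$ and $u(X)YV$, where $u$ runs over the words of length less than $d$ and $X,Y$ are evaluated at $g$. Expanding $P$ gives
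$$H(g_\theta)=H(g)+F\,Q(\theta)\,F^*,$$
where $Q$ is a matrix of trigonometric polynomials whose size and degree are bounded independently of $N$.

Discarding a null set of $x$, assume that no $x_a$ is an eigenvalue of $H(g)$. Put $M_a=F^*(x_a-H(g))^{-1}F$. The map $\xi\mapsto\psi=(x_a-H(g))^{-1}F\xi$ is a bijection from $\ker(1-Q(\theta)M_a)$ onto $\ker(H(g_\theta)-x_a)$, with inverse $\psi\mapsto Q(\theta)F^*\psi$. In terms of $\xi$, the quantities $w^*\psi$ and $v_{ab}^*\psi$ are linear forms, and $|\psi|^2$ is a quadratic form. Since $\partial_{\theta_1}g_\theta=Z_1g_\theta$, we also have
$$\psi^*(Z_1H)(g_\theta)\psi=\xi^*M_a\,\partial_{\theta_1}Q(\theta)\,M_a\xi .$$
Let $\Sigma$ be the set of $\theta$ at which the $x_a$ are simple eigenvalues and $\Phi=(x,\zeta)$. By the above, in the coordinates $\cos\theta_l,\sin\theta_l$, it belongs to a semi-algebraic family which does not depend on $N$. A point of $\Sigma$ at which $\det(\partial\Phi/\partial\theta)\ne0$ is isolated in $\Sigma$, because the positions of the $x_a$ in the ordered spectrum are locally constant on $\Sigma$. By Theorem \ref{semi}(i) there are at most $C$ such points. The area formula now gives, for $0<\delta\le1$,
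\begin{equation}\label{area}
\int 1_{\tau(g_\theta)\le\delta}\sum\nolimits'\varphi(\Phi)\Big|\det\frac{\partial\Phi}{\partial\theta}\Big|\,d\theta\le C\,1_{\min_\theta\tau(g_\theta)\le\delta}\int\varphi .
\end{equation}

We take expectations. We have $\partial_{\theta_l}g_\theta=Z_l'g_\theta$, where $Z'_1=Z_1$ and $Z'_l$ is the conjugate of $Z_l$ by the product of the preceding exponentials. For fixed $\theta$, the tuple $(Z'_1,\dots,Z'_q,g_\theta)$ has the law of $(Z_1,\dots,Z_q,g)$. So the left side of \eqref{area} has expectation $(2\pi)^q\,\E[1_{\tau\le\delta}\sum'\varphi(\Phi)|J|]$.

If $\tau(g_\theta)\le\delta$ at one point, then $\tau(g_\theta)\le2\delta$ on a cube of side $\delta/q$. By Markov's inequality, the indicator on the right of \eqref{area} has expectation at most $C\delta^{-q}\PP(\tau\le2\delta)$. Multiply the resulting inequality by $\delta^{-p}$ and sum over $\delta=1,\frac12,\frac14,\dots$
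\end{proof}

\subsection{The upper bound}
\begin{proof}[Proof of Theorem \ref{crit}{\rm(i)}]
We use choice (A). Fix $g$ and a tuple $\lambda\in I^k$. Complete the $\psi_a$ to an orthonormal eigenbasis, and write $h_{ia}(Z)=\psi_i^*(ZH)\psi_a$. First order perturbation theory gives $Z\lambda_a=h_{aa}(Z)$ and
$$Z\zeta_{ab}=\frac1{w^*\psi_a}\sum_{i\ne a}\frac{h_{ia}(Z)}{\lambda_a-\lambda_i}\big(v_{ab}^*\psi_i-\zeta_{ab}\,w^*\psi_i\big).$$
The Gaussian variables $t_{ab}=v_{ab}^*\psi_b$, $(a,b)\in\mathcal F$, are independent of all the other coordinates of $w$ and of the $v_{ab}$ in this basis, hence of $\zeta$. As a polynomial in their real coordinates, $J$ has degree at most $\beta|\mathcal F|$. Its homogeneous part of that degree has modulus
$$\prod_{\mathcal F}\Big|\frac{t_{ab}}{(\lambda_a-\lambda_b)\,w^*\psi_a}\Big|^\beta\;\big|\det(\ell(Z_1),\dots,\ell(Z_q))\big|,$$
where $\ell(Z)=\big((h_{aa}(Z))_a,(h_{ba}(Z))_{\mathcal F}\big)\in\R^q$. On a finite-dimensional space of polynomials, the Gaussian $L^1$ norm dominates that of the top homogeneous part, up to a constant. Integrate first in $t$, and then restrict to the event that $1\le|w^*\psi_a|\le2$ and $|v_{ab}^*\psi_a|\le1$ for all $a,b$. We get
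$$\E_{v,w}\big[1_{\max|\zeta_{ab}|\le1}|J|\big]\ge c\prod_{\mathcal F}|\lambda_a-\lambda_b|^{-\beta}\,\big|\det(\ell(Z_1),\dots,\ell(Z_q))\big| .$$

For a unit vector $e\in\R^q$ we have $\langle e,\ell(Z)\rangle=\Tr(\gamma\psi^*(ZH)\psi)$ with $|\gamma|\ge1/\sqrt2$. By \eqref{grad} and \eqref{first}, $\E|\langle e,\ell(Z)\rangle|\ge c\tau/N$. The modulus of a determinant is the product of the distances from each column to the span of the preceding ones. Hence $\E_Z|\det(\ell(Z_l))|\ge(c\tau/N)^q$.

Apply Lemma \ref{count} with $p+q$ in place of $p$, and with
$$\varphi(x,\zeta)=f(x)\,1_{\max|\zeta_{ab}|\le1}\prod_{\mathcal F}|x_a-x_b|^\beta .$$
It gives
$$\E\Big[\tau^{-p}\sum\nolimits'f(\lambda)\Big]\le C\,\E[\tau^{-p-2q}]\,N^k\int f(x)\prod_{\mathcal F}(N|x_a-x_b|)^\beta dx .$$
Finally, partition $I^k$ according to the set $\mathcal F$ of pairs with $N|x_a-x_b|\le1$.
\end{proof}

\subsection{The Lipschitz bound}
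\begin{proof}[Proof of Theorem \ref{crit}{\rm(ii)}]
Simplicity follows from Lemma \ref{multiple}, since $k+1\ge2$. We may assume that the negative moments of $\tau$ occurring below are finite. Let $f$ be smooth, with compact support in the open set of the statement.

For a tuple $\lambda\in I^k$, let $\Delta$ be the least distance from one of the $\lambda_a$ to another eigenvalue of $H$. Let $\Gamma$ be the Gram matrix of the gradients $\nabla\lambda_a\in\mathfrak g$, and let $\Pi$ be the projection onto their orthogonal complement. Let $\mathcal B_b$ be the bilinear form $(Z,Z')\mapsto ZZ'\lambda_b$. The assumptions on $\tau$ and second order perturbation theory give
\begin{equation}\label{bounds}
\Gamma\ge\tau^2,\qquad|\nabla\lambda_a|\le C\tau^{-C},\qquad|\mathcal B_b(Z,Z')|\le C\tau^{-C}(1+\Delta^{-1})|Z||Z'| .
\end{equation}
The vector field $V=\sum_b(\Gamma^{-1})_{1b}\nabla\lambda_b$ satisfies $V\lambda_a=\delta_{1a}$. Invariant vector fields have zero divergence, so
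$$\operatorname{div}V=\sum_b(\Gamma^{-1})_{1b}\Tr\mathcal B_b+\sum_b\big\langle\nabla(\Gamma^{-1})_{1b},\nabla\lambda_b\big\rangle .$$
Write $m_b=\Tr(\mathcal B_b\Pi)$. Since $1-\Pi$ has rank $k$, \eqref{bounds} yields
\begin{equation}\label{div}
|\operatorname{div}V|\le C\tau^{-C}\Big(1+\Delta^{-1}+\sum_b|m_b|\Big).
\end{equation}
We estimate the last two terms in turn.

First, $\Delta^{-1}$ is at most $N$ plus the sum of the $|\lambda_a-\lambda'|^{-1}$, over $a$ and over the other eigenvalues $\lambda'$ within $1/N$ of $\lambda_a$. Apply part (i) with $k$ if $\lambda'$ belongs to the tuple, and with $k+1$ otherwise. As $\beta\ge1$, we obtain for each fixed $p$
\begin{equation}\label{gap}
\E\Big[\tau^{-p}\sum\nolimits'|f(\lambda)|\Delta^{-1}\Big]\le C\,\E[\tau^{-C}]N^{k+1}\int|f| .
\end{equation}
In the same way, for fixed $N$ and $\eps\to0$,
\begin{equation}\label{cut}
\E\Big[\tau^{-p}\sum\nolimits'|f(\lambda)|1_{\Delta\le2\eps}\Big]=O(\eps^2).
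\end{equation}

To estimate $m_b$ we use choice (B), with $g$ and $\lambda$ fixed. Let $J_0=\det(Z_{l+1}\lambda_a)_{a,l\le k}$. Scalar matrices act trivially on $H$. So the gradients have trace zero, and $\mathcal B_b$ vanishes when one of its arguments is scalar. By \eqref{cov}, $\E J_0^2=k!\,\kappa_N^k\det\Gamma$. Moreover $J=\omega(Z_1,\dots,Z_{k+1})$, where
$$\omega=d\lambda_1\wedge\dots\wedge d\lambda_k\wedge N\mathcal B_b(\cdot,Z_1).$$
Expanding $J_0$ and averaging $JJ_0$ over $Z_2,\dots,Z_{k+1}$ gives
$$k!\,\kappa_N^k\,\omega(Z_1,\nabla\lambda_1,\dots,\nabla\lambda_k)=\pm k!\,\kappa_N^k\det\Gamma\cdot N\mathcal B_b(\Pi Z_1,Z_1).$$
The average of $\mathcal B_b(\Pi Z_1,Z_1)$ is $\kappa_Nm_b$. By the Cauchy--Schwarz inequality,
$$(\E_ZJ^2)^{1/2}\ge N\kappa_N|m_b|\,(k!\,\kappa_N^k\det\Gamma)^{1/2}\ge c\,\tau^kN^{-k-1}|m_b| .$$
Now $J$ is homogeneous in each $Z_l$, and $\E_Z\zeta^2\le C\tau^{-C}$. By the Cauchy--Schwarz inequality and \eqref{moments},
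$$\E_Z\frac{|J|}{1+\zeta^2}\ge\frac{(\E_Z|J|^{1/2})^2}{\E_Z(1+\zeta^2)}\ge c\,\tau^CN^{-k-1}|m_b| .$$
Lemma \ref{count} with $\varphi=|f(x)|/(1+\zeta^2)$ shows that \eqref{gap} also holds with $|m_b|$ in place of $\Delta^{-1}$.

It remains to integrate by parts. Let $\chi$ be smooth, equal to $0$ on $[0,1]$ and to $1$ on $[2,\infty)$. For each choice of $k$ distinct positions in the ordered spectrum, $\chi(\Delta/\eps)\chi(\tau/\eps)f(\lambda)V$ is a Lipschitz vector field on $G$, so its divergence has mean zero. The terms in which a cutoff is differentiated are $O(\eps)$, by \eqref{cut} and because $1_{\tau\le2\eps}\le4\eps^2\tau^{-2}$. Letting $\eps\to0$ and using \eqref{div}, we get
$$\Big|\int\rho_k\,\partial_1f\Big|=\Big|\E\sum\nolimits'f(\lambda)\operatorname{div}V\Big|\le C\,\E[\tau^{-C}]N^{k+1}\int|f| .$$
The other derivatives are bounded by symmetry.
\end{proof}

\section{The square case}

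\subsection{A result of regularity for polynomials}

\begin{Th}\label{main}
Let $P$ be a self-adjoint non-composite polynomial with coefficients in $\F$, which involves $z_1$ and at least one other variable. Let $Y_1,\dots,Y_n$ be independent diffuse matrices, and assume that the law of $Y_1$ is invariant under conjugation by $U_\beta(N)$. Let $A_1,\dots,A_n\in M_N(\F)$ be deterministic, self-adjoint, and bounded in norm uniformly in $N$. Then
$$P(A_1+Y_1,\dots,A_n+Y_n)$$
has property {\rm(R)} on every compact set $I$ disjoint from the finite set $\Ex(P)$. The constants depend on the $A_j$ only through the bound on their norms.
\end{Th}

In view of Theorem \ref{crit}, we need a control with bounded negative moments. We shall show that the eigenvectors satisfy no relation of low degree other than their eigenvalue equations.

Write each polynomial as $f=f(0)+\sum_jz_jL_jf$. Let $K$ be the $\F$-span of the $L_{j_1}\cdots L_{j_s}P$ with $s\ge1$. It contains $1$, and its elements have degree less than $d=\deg P$. The space
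$$K'=\F\oplus z_1K\oplus\dots\oplus z_nK$$
contains $K$ and $P$, and has dimension $n\dim K+1$. Given a tuple $X$ of matrices and a $k$-frame $\psi$, define
$$\Psi:(K')^k\to\F^N,\qquad\Psi f=\sum_af_a(X)\psi_a .$$

\begin{lem}\label{alg}
Assume $P(X)\psi_a=x_a\psi_a$ with $x_a\in\R\setminus\Ex(P)$, and put $W=\Psi(K^k)$. If
$$\dim(W+X_1W+\dots+X_nW)\ge n\dim W,$$
then $\ker\Psi=\bigoplus_a\F(P-x_a)$.
\end{lem}

\begin{proof}
Complexifying, we may assume $\F=\C$. We use stability in the sense of King \cite{Ki}. A \emph{module} is a pair $(S,S')$ of finite-dimensional spaces with $n+1$ linear maps $1,z_1,\dots,z_n:S\to S'$. Its \emph{defect} is $\dim S'-n\dim S$, and this is additive in exact sequences. A module is \emph{stable} if it has defect zero and all its nonzero proper submodules have positive defect. By additivity, a nonzero morphism between stable modules is an isomorphism. Subtracting an eigenvalue shows that the endomorphisms of a stable module are scalars. Put $M_x=(K,K'/\C(P-x))$, which has defect zero.

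\emph{Step 1: $M_x$ is stable for $x\in\R\setminus\Ex(P)$.} Let $(S,S')$ be a nonzero submodule. If $S=0$, the defect is positive. Otherwise let $q$ be a nonzero element of $S$ of least degree. The sum $\sum z_jS$ is direct and does not contain $q$. Thus $\widetilde S=S+\sum z_jS$ has dimension at least $n\dim S+1$, and the defect is nonnegative.

Suppose it is zero. Then $\widetilde S=\C q\oplus\bigoplus z_jS$, and $\widetilde S$ contains $P-x$. By induction on the degree, every element of $S$ is a left multiple of $q$. Hence so is $P-x$. Since $\deg q<d$ and $P-x$ does not factor, $q$ is constant. Then $\C\oplus\bigoplus z_jS$ contains $P$ and $S$, so $S$ contains the $L_jP$ and is invariant under the $L_j$. Therefore $S=K$, and the submodule is $M_x$.

\emph{Step 2: $M_x\simeq M_y$ implies $x=y$.} Let $\mathcal N_x$ be the kernel of the surjection
$$K^{n+1}\to K'/\C(P-x),\qquad(f_0,\dots,f_n)\mapsto f_0+\sum z_jf_j .$$
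It has the same dimension as $K$. For $X\in M_N(\C)^n$, consider the map
$$\operatorname{Hom}(K,\C^N)\to\operatorname{Hom}(\mathcal N_x,\C^N),\qquad\Theta\mapsto\Big[(f_j)\mapsto\Theta f_0+\sum X_j\Theta f_j\Big].$$
Choose a basis $1,e_2,\dots,e_m$ of $K$ adapted to the filtration by degree. A basis of $\mathcal N_x$ is given by the relation $P(0)-x+\sum z_jL_jP=0$ and the relations $e_s-e_s(0)-\sum z_jL_je_s=0$, $s\ge2$. The latter are block unitriangular in the unknowns $\Theta e_2,\dots,\Theta e_m$, and the Schur complement is $P(X)-x$. So the determinant of our map is $\det(P(X)-x)$.

An isomorphism $M_x\simeq M_y$ changes only the bases of $K$ and $\mathcal N_x$. Hence there is $\omega\ne0$ such that $\det(P(X)-y)=\omega^N\det(P(X)-x)$ for all $N$ and $X$. Compare the terms of degree $dN$, and apply Theorem \ref{bertini}(ii) to the top homogeneous part of $P$. We get $\omega^N=1$ for all large $N$, so $\omega=1$. Taking $N=1$ and $X=0$ gives $x=y$.

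\emph{Step 3.} The map $\Psi$ induces a morphism from $\bigoplus M_{x_a}$ onto $(W,W+\sum X_jW)$. By hypothesis, its kernel has defect at most zero. Projecting on one summand at a time shows that all submodules of $\bigoplus M_{x_a}$ have nonnegative defect. So if the kernel is nonzero, it contains a minimal nonzero submodule of defect zero, which is stable. The projection of this submodule on each $M_{x_a}$ is zero or an isomorphism. By Step 2, the nonzero projections all have the same target, and so they are proportional. The submodule therefore contains a nonzero tuple of constants. This contradicts the linear independence of the $\psi_a$.
\end{proof}

From now on $X_j=A_j+Y_j$. For an $r$-frame $W$, write $\mathbf XW=[W,X_1W,\dots,X_nW]$. The next lemma is the probabilistic input. It implies in particular that the hypothesis of Lemma \ref{alg} holds almost surely for large $N$.

\begin{lem}\label{expand}
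Let $S\subset\F^{N\times(n+1)r}$ be a deterministic subspace of dimension at most $(nr-1)N$. Let $R\ge1$, $\delta>0$ and $N\ge C$. The probability that $\max\|X_j\|\le R$ and that $\dist(\mathbf XW,S)\le\delta$ for some $r$-frame $W$ is at most $(CR^C\delta^{\beta/2})^N$.
\end{lem}

\begin{proof}
We may assume $\delta\le1$. Consider the matrices $[W,T_1,\dots,T_n]$ within $\delta$ of $S$, with $W$ a frame and $\|T_j\|\le R$. They have a $4\delta$-net of size at most $(CR/\delta)^{\beta(nr-1)N}$. On our event, some point of the net satisfies $|X_jW-T_j|\le8R\delta$ for all $j$. By independence and Definition \ref{diffuse} with $\eta=1/2n$, this has probability at most $C^N(8R\delta)^{\beta(nr-1/2)N}$ for each point. Multiply the two bounds.
\end{proof}

Enlarging $I$, we assume that it is a finite union of compact intervals disjoint from $\Ex(P)$, whose interior contains the original set. For a $k$-frame $\psi$ and $x\in I^k$ put
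$$\eps=\max_a|(P(X)-x_a)\psi_a|,\qquad\sigma=\min_{|\gamma|=1}|[Y_1,D(\gamma)]|,$$
and let $\tau_k=\min_{\psi,x}(\eps+\sigma)$.

\begin{propo}\label{tail}
For all $k,p$ there is $C$ such that $\PP(\tau_k\le\delta)\le C\delta^p$ for all $\delta>0$ and $N\ge C$.
\end{propo}

\begin{proof}
Let $R=1+\sum(\|A_j\|+\|Y_j\|)$, and fix a scalar product on $K'$. Choose a word of degree $d$ occurring in $P$, and let $K''\supset K$ be the hyperplane of $K'$ on which its coefficient vanishes. Let $\pi_x$ be the projection of $(K')^k$ onto $(K'')^k$ along $\bigoplus\F(P-x_a)$. We have
\begin{equation}\label{approx}
\|\Psi\|\le CR^d,\qquad|X_j\Psi f-\Psi\pi_xz_jf|\le C\eps|f|\quad(f\in K^k).
\end{equation}
Let $s$ be the least singular value of $\Psi$ on $(K'')^k$. Put $r_0=k\dim K$, so that $\dim(K'')^k=nr_0$.

Set $\alpha=\delta^{-\eta}$, where $\eta,\eta'\in(0,1)$ are small constants chosen below. Since $\PP(R>\alpha^{\eta'})\le C_p\delta^p$, it suffices to prove that the following event is negligible: $R\le\alpha^{\eta'}$, and $\eps+\sigma\le\delta$ for some $\psi,x$. We distinguish two cases.

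\emph{Case 1: $s\le1/\alpha$.} Let $e(X)$ be the minimum, over $1\le r\le r_0$ and $r$-frames $W$, of the $nr$-th largest singular value of $\mathbf XW$. We claim that there are $m$ and $C$, independent of $N$, such that
\begin{equation}\label{loj}
e(X)^m\le CR^m(\eps+s).
\end{equation}
Choose a space $E_0\supset\Psi(K^k)$ of dimension $r_0$, and a space $E_1\supset E_0+\sum X_jE_0$ of dimension $(n+1)r_0$. Identify them isometrically with fixed coordinate spaces. Let $X'$ be the compression of $X$ to $E_1$. It agrees with $X$ on $E_0$. By induction on the degree, $f(X')\psi_a=f(X)\psi_a$ for $f\in K'$, so $\eps$ and $s$ are unchanged. Define $e'(X')$ like $e$, using only frames in $E_0$. Then $e(X)\le e'(X')$.

Now $e'$ and $\eps+s$ are continuous semi-algebraic functions on the closed semi-algebraic set of all $(X',\psi,x)$ with $\Psi(K^k)\subset E_0$, which does not depend on $N$. If $\eps+s=0$, then $e'=0$ by Lemma \ref{alg}. Theorem \ref{semi}(ii) gives \eqref{loj}.

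Thus, for some $r$ and $W$, the matrix $\mathbf XW$ is within $\delta_1=C\alpha^{\eta'-1/m}$ of a matrix $FM$, where $F$ is an $(nr-1)$-frame and $|M|\le CR$. Round $M$ to a $\delta_1$-net, which has at most $C\alpha^C$ points. For fixed $M$, the set $\{FM:F\in\F^{N\times(nr-1)}\}$ is a subspace of dimension at most $(nr-1)N$. By Lemma \ref{expand}, Case 1 has probability at most
$$C\alpha^C\big(C\alpha^{C\eta'-\beta/2m}\big)^N .$$
It is therefore negligible if $\eta'$ is small.

\emph{Case 2: $s>1/\alpha$.} Write $y\lesssim y'$ for $y\le C\alpha^Cy'$, with an exponent independent of $\eta$.

The tensor $\partial P=\sum_uu\otimes L_1L_uP$ lies in $\F\langle z\rangle\otimes K$; here $L_u$ removes the prefix $u$. Since $P=P^*$, it also lies in $K^*\otimes\F\langle z\rangle$, where $K^*=\{f^*:f\in K\}$. So it is a nonzero element of $K^*\otimes K$. It follows that $D(\gamma)=\Psi(\mathsf c\otimes\gamma)\Psi^*$, where $\Psi$ is restricted to $K^k$ and $\mathsf c$ is a fixed nonzero matrix. For the minimizing $\gamma$, the self-adjoint matrix $D=D(\gamma)$ has its range in $\Psi(K^k)$, and
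$$\|D\|\ge cs^2,\qquad|[Y_1,D]|\le\delta .$$
As $D$ has rank at most $r_0$, some nonempty set of its nonzero eigenvalues is at distance at least $\|D\|/r_0$ from the rest of its spectrum. The corresponding projection $\Pi$ satisfies $|(1-\Pi)Y_1\Pi|\le r_0\delta/\|D\|$. Take an eigenvector of $\Pi Y_1\Pi$ in the range of $\Pi$. After rescaling, we obtain a unit vector $f\in K^k$ and a real number $b$, with $|b|\le\alpha$, such that $|(Y_1-b)\Psi f|\lesssim\delta$. Put $f'=\pi_xz_1f$. By \eqref{approx},
\begin{equation}\label{extra}
|\Psi f'-(A_1+b)\Psi f|\lesssim\delta .
\end{equation}
This is a constraint on $\Psi$ in which the random matrices no longer appear.

Choose $Q:\F^{r_0}\to K^k$ such that $W=\Psi Q$ is a frame. Then $\|Q\|\le\alpha$ and, by \eqref{approx},
\begin{equation}\label{lin}
\big|\mathbf XW-[\Psi Q,\Psi\pi_xz_1Q,\dots,\Psi\pi_xz_nQ]\big|\lesssim\delta .
\end{equation}
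Round the parameters $(f,b,x,Q)$ to a $\delta$-net of their range, which has at most $C\delta^{-C}$ points. This preserves \eqref{extra} and \eqref{lin}.

The vector $f'$ is never a multiple of $f$. Indeed, $f'=tf$ would give $(z_1-t)f_a\in\F(P-x_a)$ for each $a$. Taking $f_a\ne0$, either $P-x_a$ would factor or $P$ would involve only $z_1$. By compactness, $\dist(f',\F f)\ge c$. Consequently the map $\Theta\mapsto\Theta f'-(A_1+b)\Theta f$, from $\operatorname{Hom}((K'')^k,\F^N)$ to $\F^N$, has a right inverse of norm at most $C$. Its kernel has dimension $(nr_0-1)N$, and by \eqref{extra} the distance from $\Psi$ to this kernel is $\lesssim\delta$.

By \eqref{lin}, $\mathbf XW$ is at distance $\lesssim\delta$ from a linear image of this kernel, which depends only on the parameters and on $A_1$. By Lemma \ref{expand}, Case 2 has probability at most $C\delta^{-C}(C\alpha^C\delta^{\beta/2})^N$. It is therefore negligible if $\eta$ is small.
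\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Replace $Y_1$ by $gY_1g^*$, with $g$ Haar distributed and independent. This changes neither the law of the model nor $R$. As functions of $g$, the $\tau_l$ are $C_0R^d$-Lipschitz for some $C_0\ge1$. Hence, conditionally on the $Y_j$,
$$\tau=\frac{\min(1,\tau_1,\dots,\tau_{k+1})}{C_0R^d}$$
is a $(k+1)$-control on $I$, and $\tau\le1/R$. By Proposition \ref{tail} and the moment bounds on $R$, each negative moment of $\tau$ is bounded for large $N$. Apply Theorem \ref{crit} conditionally, on the interior of $I$, and take expectations.
\end{proof}

\noindent{\bf Examples.}
\begin{enumerate}
\item For $z_1+z_2$, $z_1z_2+z_2z_1$ and $i(z_1z_2-z_2z_1)$, the set $\Ex(P)$ is empty. For the last two, this is because the quadratic part of a product of two affine polynomials has rank one. Splitting a Gaussian matrix into two independent halves, we obtain (R) in particular for a bounded matrix plus a GOE or GUE matrix.
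\item For $P=z_1z_2z_1$ we have $0\in\Ex(P)$, and this point must be removed. Indeed, for GUE matrices a proportion of order at least $\sqrt\eps$ of the eigenvalues lies in $[-\eps,\eps]$ as $N\to\infty$, by the min-max principle.
\item Non-compositeness is needed for repulsion. If $Q(X)$ has opposite eigenvalues, then $Q(X)^2$ has a double eigenvalue, and for a GUE matrix opposite eigenvalues away from $0$ do not repel.
\end{enumerate}

\subsection{A result of convergence of densities}\label{conv}
Let $X_1,\dots,X_n$ be independent GOE or GUE matrices, with off-diagonal variance $1/N$. Let $\mu_P$ be the law of $P$ evaluated at a free standard semicircular family. For nonconstant $P$ it has no atoms and an algebraic Cauchy transform \cite{SS}. So it has a density $\varrho$, which is continuous outside a finite set.

Guionnet, Huang and Wang \cite[Theorem 1.4]{GHW} proved the following for non-composite $P$. For all but finitely many $x$ with $0<\varrho(x)<\infty$, the point process $\sum_i\delta_{N\pi\varrho(x)(\lambda_i-x)}$ converges in law, for the vague topology, to the $\mathrm{Sine}_\beta$ process of intensity $1/\pi$. This subsection is the only place where we use their theorem.

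\begin{Th}\label{tv}
{\rm(i)} Let $P$ be as in Theorem \ref{main}. For all but finitely many $x$ with $0<\varrho(x)<\infty$, and for every $k$,
$$(N\pi\varrho(x))^{-k}\rho_k\Big(x+\frac{\xi_1}{N\pi\varrho(x)},\dots,x+\frac{\xi_k}{N\pi\varrho(x)}\Big)$$
converges locally uniformly in $\xi$ to the $k$-point function of $\mathrm{Sine}_\beta$. In particular $\rho_1(x)/N\to\varrho(x)$. The mean spectral measure converges to $\mu_P$ in total variation.

{\rm(ii)} For GUE matrices and every self-adjoint polynomial $P$,
$$\sup_f\Big|\E\frac1N\Tr f(P(X))-\int f\,d\mu_P\Big|\longrightarrow0,$$
where the supremum is over all Borel functions with $|f|\le1$.
\end{Th}

\begin{proof}
(i) Remove also the points of $\Ex(P)$. By \eqref{R}, all moments of the number of rescaled points in a bounded interval are bounded. So convergence in law implies vague convergence of the correlation measures. By (R), the rescaled correlation functions are uniformly bounded and uniformly Lipschitz on compact sets. The Arzel\`a--Ascoli theorem gives locally uniform convergence. Then $\int(\varrho-\rho_1/N)_+\to0$ by dominated convergence. For probability measures, this implies convergence in total variation.

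(ii) We may assume that $P$ is not constant. By Bergman's theorem \cite{Ber}, its centralizer in $\C\langle z\rangle$ is a polynomial ring $\C[Q]$. This ring is invariant under the adjoint, so $Q^*$ is an affine function of $Q$, and we may take $Q=Q^*$. Then $P=h(Q)$ with $h$ real. The polynomial $Q$ is not composite, since an inner polynomial would commute with $P$ and have smaller degree. Total variation does not increase under push-forward, so it suffices to treat $Q$. If $Q$ involves at least two variables, relabel them and apply (i). Otherwise $Q$ is affine in one variable, and (i) applies after writing that GUE matrix as $(X'+X'')/\sqrt2$.
\end{proof}

\subsection{Sums with arbitrary limit laws}\label{sums}
For a sum we can allow atoms and, for the mean density, unbounded matrices. The first part of the next theorem is a finite-dimensional counterpart of the boundedness theorem of \cite{Be2}.

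\begin{Th}\label{sum}
Let $A,B\in M_N(\F)$ be deterministic self-adjoint matrices whose spectral measures converge weakly to probability measures $\mu,\nu$, neither of which is a point mass. Let $U$ be Haar distributed on $U_\beta(N)$, and consider the finite set
$$\Ex=\{a+b:\ \mu(\{a\})+\nu(\{b\})\ge1\}.$$

{\rm(i)} On every closed set $I$ disjoint from $\Ex$, the matrix $A+UBU^*$ satisfies $\rho_1\le CN$ for $N\ge C$.

{\rm(ii)} If $\|A\|$ and $\|B\|$ are bounded, then every point outside $\Ex$ has a neighbourhood on which {\rm(R)} holds.
\end{Th}

\begin{proof}
For $\kappa>0$, let $S_A(a)$ be the spectral subspace of $A$ for $[a-\kappa,a+\kappa]$, and define $S_B(b)$ likewise. There are $\kappa,\eta\in(0,1)$ such that, for large $N$,
\begin{equation}\label{mass}
\dim S_A(a)+\dim S_B(b)\le(1-\eta)N\quad\text{whenever }\dist(a+b,I)\le\kappa .
\end{equation}
Otherwise, let $\kappa,\eta\to0$ and $N\to\infty$ along counterexamples, with $a$ and $b$ converging in $[-\infty,\infty]$. The limits satisfy $\mu(\{a\})+\nu(\{b\})\ge1$. Both masses are less than $1$, hence both are positive. So $a,b$ are finite and $a+b\in I\cap\Ex$, a contradiction.

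(i) We apply section 3 with $P=z_1$ and $Y=UBU^*$. Let $\psi$ be a unit eigenvector with eigenvalue $x\in I$. Put $b=\psi^*Y\psi$ and $a=x-b$. Then
$$|(A-a)\psi|=|(Y-b)\psi|=\sigma(U,\psi)/\sqrt2 .$$
Round $a,b$ to the nearest points $a',b'$ of $\frac\kappa2\mathbb Z$. The vector $\psi$ is within $2\sigma/\kappa$ of both $S_A(a')$ and $US_B(b')$. Define
$$\tau(U)=\frac\kappa2\min\max\big(\dist(\psi,S_A(a')),\dist(\psi,US_B(b'))\big),$$
the minimum being over all unit vectors $\psi$ and all grid points with $\dist(a'+b',I)\le\kappa$. This function is $1$-Lipschitz and bounds $\sigma$ from below. Only $O(N^2)$ pairs of grid points give two nonzero subspaces. By \eqref{mass} and Lemma \ref{frames}(ii), the event $\{\tau\le\delta\}$ is negligible. So $\tau$ is a $1$-control with $\E\tau^{-2}\le C$, and Theorem \ref{crit}(i) bounds the density of the simple eigenvalues.

If an eigenvalue in $I$ is multiple, Lemma \ref{multiple} shows that, almost surely, $Y$ commutes with $\psi_1\psi_1^*-\psi_2\psi_2^*$. It then commutes with $\psi_1\psi_1^*$, and $\tau=0$. This has probability zero.

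(ii) Let $x_0\notin\Ex$, take $\kappa$ from \eqref{mass} with $I=\{x_0\}$, and put $J=[x_0-\kappa/2,x_0+\kappa/2]$. Define $\tau_k=\min(\eps+\sigma)$ as before, with $x\in J^k$. As in the proof of Theorem \ref{main}, it suffices to show that $\{\tau_k\le\delta\}$ is negligible for each $k$.

Suppose $\eps+\sigma\le\delta$, and put $T=(1-\psi\psi^*)Y\psi$. Since $T\gamma=(1-\psi\psi^*)[Y,\psi\gamma\psi^*]\psi$, the least singular value of $T$ is at most $\delta$. Hence, for one of the $k$ numbers $\delta_1=\delta^{1/2},\delta^{1/4},\dots,\delta^{1/2^k}$, no singular value lies in $(\delta_1^2,\delta_1]$. Let $m\ge1$ be the number of singular values which are at most $\delta_1^2$.

The singular value decomposition of $T$ gives a $(2k-m)$-frame $F=(F_0,F_1,F_2)$, with blocks of $m$, $k-m$ and $k-m$ columns, such that $(F_0,F_1)$ has the same range as $\psi$ and
\begin{align*}
YF_0&=F_0\mathsf b+F_1\mathsf b_1,&YF_1&=F_0\mathsf b_1^*+F_1\mathsf b_2+F_2\mathsf t,\\
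AF_0&=F_0\mathsf a+F_1\mathsf a_1,&AF_1&=F_0\mathsf a_1^*+F_1\mathsf a_2-F_2\mathsf t,
\end{align*}
up to errors $O(\delta_1^2)$. The coefficient matrices are bounded, $\mathsf t$ is diagonal with entries at least $\delta_1$, and $\mathsf a,\mathsf b$ are self-adjoint with $\|\mathsf a+\mathsf b-x_0\|\le\kappa/2+O(\delta_1^2)$. We round the coefficients to a $\delta_1^2$-net of such data, which has at most $C\delta^{-C}$ points. By Weyl's inequality, for small $\delta$ the eigenvalues $\alpha_s$ of $\mathsf a$ and $\alpha_s'$ of $\mathsf b$ can be paired so that $|\alpha_s+\alpha'_s-x_0|\le\kappa$.

Let $e_s$ be the eigenvectors of $\mathsf a$. Let $\mathcal S_A$ be the space of triples $(F_0,F_1,F_2)$ such that $(AF_0-F_0\mathsf a-F_1\mathsf a_1)e_s\in S_A(\alpha_s)$ for every $s$, and such that the equation for $AF_1$ holds exactly. In this space $F_1$ is free, $F_0e_s$ is determined modulo $S_A(\alpha_s)$, and $F_2$ is determined. So
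$$\dim\mathcal S_A=(k-m)N+\sum_s\dim S_A(\alpha_s).$$
Correcting $F_0$ by $O(\delta_1^2)$ and then $F_2$ by $O(\delta_1)$, we find $\dist(F,\mathcal S_A)=O(\delta_1)$. In the same way $\dist(F,U\mathcal S_B)=O(\delta_1)$, where $\mathcal S_B$ is defined from $B$ and the first line of equations. By \eqref{mass},
$$\dim\mathcal S_A+\dim\mathcal S_B\le(2k-m)N-m\eta N .$$
Lemma \ref{frames}(ii) concludes the proof.
\end{proof}

\begin{rmq}
No point of $\Ex$ can be dropped. If $\mu(\{a\})+\nu(\{b\})\ge1$, one can choose $A,B$ so that the multiplicities of $a$ and $b$ add up to more than $N$, and then $a+b$ is always an eigenvalue. Part (ii) has to be local: the nontrivial eigenvalues of a sum of two projections come in pairs $x,2-x$.
\end{rmq}

\section{The rectangular case}

\subsection{Main result}
Let $A,B$ be deterministic complex $N\times M$ matrices, with $N/M\to\lambda\in(0,1)$. Assume that their symmetrized singular laws converge weakly to probability measures $\mu,\nu$, both different from $\delta_0$. No bound on the norms is assumed. Let $U,V$ be independent Haar unitary matrices, and put $Y=UBV$. Consider the finite set
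$$\Ex=\big\{x\ge0:\ \mu(\{0\})+\nu(\{x\})\ge1\ \text{ or }\ \mu(\{x\})+\nu(\{0\})\ge1\big\}.$$

\begin{Th}\label{rect}
On every closed set $I\subset[0,\infty)$ disjoint from $\Ex$, the one-point function of the singular values of $A+UBV$ is at most $CN$ for $N\ge C$.
\end{Th}

\begin{proof}
Write $\widehat A=\left(\begin{smallmatrix}0&A\\A^*&0\end{smallmatrix}\right)$. Then $\widehat Y=g\widehat Bg^*$ with $g=\operatorname{diag}(U,V^*)$, and we apply section 3 to $\widehat A+\widehat Y$ with the block group.

An eigenvector for an eigenvalue $x>0$ has the form $\psi=(u,v)/\sqrt2$ with unit vectors $u,v$. We have
$$2\pr[\widehat Y,\psi\psi^*]=\operatorname{diag}\big(Yvu^*-u(Yv)^*,\ Y^*uv^*-v(Y^*u)^*\big).$$
Put $b=\operatorname{Re}u^*Yv$ and $a=x-b$. The two blocks have norms at least $\sqrt2|Yv-bu|$ and $\sqrt2|Y^*u-bv|$. Hence
\begin{equation}\label{rectgrad}
|(\widehat A-a)\psi|=|(\widehat Y-b)\psi|\le\sigma(g,\psi).
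\end{equation}

We first treat small $a,b$. If $0\notin I$, choose $\kappa_0<\frac12\min I$; then $|a|,|b|\le\kappa_0$ cannot occur for $x\in I$. If $0\in I$, then $\mu(\{0\})+\nu(\{0\})<1$. Let $S^0_A,S^0_B\subset\C^N$ be the spectral subspaces of $(AA^*)^{1/2}$ and $(BB^*)^{1/2}$ for $[0,2\kappa_0]$. For small $\kappa_0$, their dimensions add up to at most $(1-\eta)N$. By Lemma \ref{frames}(ii), the function
\begin{equation}\label{theta}
\vartheta_0(g)=\min_{|u|=1}\max\big(\dist(u,S_A^0),\dist(u,US_B^0)\big)
\end{equation}
is at most $\delta$ only on a negligible event. If $|a|,|b|\le\kappa_0$, then \eqref{rectgrad} gives $\sigma\ge c\vartheta_0$.

Suppose now that $\max(|a|,|b|)>\kappa_0$. The spectral measure of $\widehat A$ tends to
$$\widehat\mu=\frac{2\lambda\mu+(1-\lambda)\delta_0}{1+\lambda},$$
and similarly for $\widehat B$. We claim that $\widehat\mu(\{a\})+\widehat\nu(\{b\})<1$ whenever $a+b\in I$ and $(a,b)\ne(0,0)$. If $a$ and $b$ are both nonzero, the sum is at most $2\lambda/(1+\lambda)$, by symmetry of $\mu$ and $\nu$. If one of them is zero, the claim is equivalent to one of the two inequalities expressing $a+b\notin\Ex$.

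The compactness argument for \eqref{mass} therefore gives the same estimate for $\widehat A,\widehat B$, in dimension $N+M$, for pairs with $\max(|a|,|b|)\ge\kappa_0/2$. Define $\vartheta_1(g)$ like the function $\tau$ in the proof of Theorem \ref{sum}(i), using these grid pairs and vectors $(u,v)$ in the product of the two spheres. By Lemma \ref{frames}(ii), $\{\vartheta_1\le\delta\}$ is negligible, and in the present case $\sigma\ge c\vartheta_1$.

Thus $\tau=c\min(\vartheta_0,\vartheta_1)$ is a $1$-control on $I\setminus\{0\}$ with $\E\tau^{-2}\le C$; we omit $\vartheta_0$ if $0\notin I$. Theorem \ref{crit}(i) bounds the density of the simple positive singular values.

Suppose that $\psi_1,\psi_2$ are orthonormal eigenvectors for the same $x>0$. Then $u_1\perp u_2$ and $v_1\perp v_2$. By Lemma \ref{multiple} and complex linearity, almost surely $\pr[\widehat Y,\cdot]$ vanishes on $\psi_1\psi_2^*$ and on $\psi_1\psi_1^*-\psi_2\psi_2^*$. In the first block, the first relation gives $Yv_1=tu_1$ and $Yv_2=\bar tu_2$ for some $t$, and the second gives $t\in\R$. The other block is treated in the same way. So $\sigma(g,\psi_1)=0$, which almost surely does not happen for $x\in I$.

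Finally, if $0\in I$, then $0$ is almost surely not a singular value, by Proposition \ref{hole} below.
\end{proof}

\subsection{Study of the spectrum around the origin}
The next result is the finite-dimensional form of the hole found in \cite[section 4.3]{BBG}. Letting $N\to\infty$, it also shows that infinite divisibility is not needed there.

\begin{propo}\label{hole}
If $\mu(\{0\})+\nu(\{0\})<1$, then the least singular value of $A+UBV$ satisfies
$$\PP(s_{\min}\le\delta)\le(C\delta^c)^N\qquad(\delta>0,\ N\ge C).$$
\end{propo}

\begin{proof}
Suppose that $|A^*u+Y^*u|\le\delta<1$ for a unit vector $u\in\C^N$, and put $t=|A^*u|$. If $t\le\sqrt\delta$, then $|A^*u|$ and $|Y^*u|$ are at most $2\sqrt\delta$. So the function $\vartheta_0$ of \eqref{theta} is at most $\sqrt\delta/\kappa_0$, and this event is negligible.

If $t>\sqrt\delta$, put $v=A^*u/t$ and consider the $N$-dimensional subspaces
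$$S_t=\{(y,A^*y/t):y\in\C^N\},\qquad T_t=\{(y,-B^*y/t):y\in\C^N\}$$
of $\C^N\oplus\C^M$. The pair of unit vectors $(u,v)$ lies in $S_t$, and within $\sqrt\delta$ of $gT_t$.

By the singular value decomposition, each of $S_t,T_t$ is an orthogonal sum of $N$ lines. As $t$ runs over $(0,\infty)$, each line turns monotonically in its own plane, by an angle at most $\pi/2$. So there is a deterministic set of at most $CN/\sqrt\delta$ values of $t$ which approximates every pair of projections onto $S_t,T_t$ within $\sqrt\delta$. For each of these values,
$$\codim T_t-\dim S_t=M-N\ge cN .$$
By Lemma \ref{frames}(ii), this case is negligible too.
\end{proof}

\end{document}
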